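\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,bm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
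\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\PPi}{\bm{\Pi}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmi}{\mathrm{i}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\title{\textsc{A Support Theorem for\\ Renormalised Wiener Model Spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large deviations, Fernique estimates and the Cameron--Martin theorem hold on every abstract Wiener model space. This article treats the support theorem, which is sensitive to renormalisation. We determine the support of the BPHZ model for every subcritical regularity structure with homogeneous kernels and without variance blow-up. It is the closure of the lifts of smooth functions, renormalised along one coset of a subgroup of the renormalisation group. The subgroup does not depend on the law of the noise: its Lie algebra is the span of the Fourier amplitudes of the trees. This extends the theorem of Hairer--Sch\"onbauer to arbitrary logarithmic subdivergences and to noises that are neither self-similar nor Gaussian, provided they have a non-degenerate Gaussian component. We also show that some hypothesis on the kernels is needed. There is a BPHZ model over white noise whose support contains no model lying above the Cameron--Martin space.
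\end{abstract}

\tableofcontents

\section{Introduction}

A centred Gaussian measure is supported on the closure of its Cameron--Martin space. Stroock and Varadhan \cite{SV} found the non-linear version of this fact for diffusions. Rough path theory later reduced their theorem to a statement about lifts: the support of the Brownian rough path is the closure of the canonical lifts $\fL(h)$ of smooth paths \cite{LQZ,FV}.

For singular stochastic PDEs the canonical lifts of the mollified noise $\xi_\eps$ diverge. The model is instead a limit
\[
Z(\xi)=\lim_{\eps\to0}\,g_\eps\cdot\fL(\xi_\eps),
\]
where $g_\eps$ typically tends to infinity in a finite-dimensional renormalisation group $\cG$ \cite{Hai,BHZ,CH,HSt}. Chouk and Friz \cite{ChF} discovered that this changes the support, which becomes invariant under certain finite renormalisations. Tsatsoulis and Weber \cite{TW} found the same for Wick powers. The most general result is due to Hairer and Sch\"onbauer \cite{HS}, who describe the support by means of a coset of a subgroup of $\cG$. Their kernels are homogeneous and their noise is Gaussian and either white or approximately self-similar. They also need technical assumptions on the logarithmically divergent subtrees, or else algebraic properties that have to be verified for the equation at hand. Table~\ref{tab} gives an overview.

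\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Structure}&\textbf{Noise}&\textbf{Reference}\\ \hline\hline
Rough paths&Gaussian&\cite{LQZ,FV}\\ \hline
Anderson model, Wick powers in 2D&white&\cite{ChF,TW}\\ \hline
Subcritical, with extra assumptions&Gaussian, self-similar at small scales&\cite{HS}\\ \hline
Subcritical&spectral gap, elliptic Gaussian part&Theorem~\ref{thm:main}\\ \hline
\end{tabular}
\caption{Support theorems on the enhanced level. In the last two rows the kernels are homogeneous and there is no variance blow-up.}
\label{tab}
\end{table}

Chiusole and Friz \cite{CF} introduced abstract Wiener model spaces (AWMS) as a common framework for Gaussian rough paths and Gaussian models. They left open whether there is a general support theorem in that framework, and how a renormalisation group and stationarity should enter it. We give the following answer.

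\begin{thm*}[Informal version of Theorems \ref{thm:main} and \ref{thm:counter}]
Suppose that the kernels are homogeneous at small scales. Evaluate the divergent trees on plane waves with generic momenta summing to zero, and let $\fa$ be the real span of the resulting vectors. Then $\fa$ is a Lie subalgebra of the Lie algebra of $\cG$. If $\xi$ is the sum of an elliptic Gaussian noise and an independent stationary noise with a spectral gap, then there is $f\in\cG$ such that
\[
\supp Z(\xi)=\overline{\{g\cdot\fL(h):\ g\in f\exp(\fa),\ h\text{ smooth}\}},
\]
and the support determines the coset $f\exp(\fa)$. For general kernels the support need not contain any model $g\cdot\fL(h)$ at all, even if $\xi$ is white.
\end{thm*}

Thus the support is universal: up to a finite renormalisation it is the same for all these noises. The last assertion shows that no such description follows from the axioms of an AWMS, even after adding stationarity and a finite-dimensional renormalisation group.

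The form of the answer is that of \cite{HS}. Two further ideas come from that paper: linear relations between the kernels of the trees should determine the subgroup, and constants can be produced by high-frequency shifts that are correlated with the noise. Our proof is otherwise different and involves no estimates on Feynman diagrams. Its only stochastic input is the uniform bound on BPHZ models under a spectral gap inequality \cite{HSt}, a method that originates in \cite{LOTT}. There are two main steps.
\begin{itemize}
\item (Rigidity) Canonical lifts satisfy linear relations, which we obtain by localising the noise and imposing twisted periodic boundary conditions. If $g_n\cdot\fL(h_n)\to\fL(0)$, then $g_n$ almost preserves these relations, and so it approaches their stabiliser. The stabiliser is automatically a group, so there is no Hopf ideal property to check.
\item (Controllability) The derivatives of the BPHZ constants with respect to a perturbation of the noise at one small scale span $\fa$. A factorisation over dyadic scales makes the inverse function theorem uniform in that scale. Logarithmic subdivergences enter only through a conjugation, which is harmless in a nilpotent group.
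\end{itemize}

\begin{rem}[Scope]
We treat constant coefficients only. The general class of noises is treated on $\R^d$. On tori and cylinders we treat Gaussian noises with short range of dependence, white noise included. Noises without a Gaussian component are covered by Theorem~\ref{thm:algebra} but not by the support theorem.
\end{rem}

\paragraph{Plan of the article:}
Section~\ref{sec:setup} collects what we use from the theory of regularity structures. Section~\ref{sec:statement} defines $\fa$ and states the results. Rigidity is proved in Section~\ref{sec:rigid}. Section~\ref{sec:response} computes the linear response of the BPHZ constants and shows that $\fa$ is a Lie algebra. Controllability is proved in Section~\ref{sec:control}. Section~\ref{sec:support} gives an abstract support criterion and deduces the main theorems. Section~\ref{sec:examples} contains examples and the counterexample.

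\section{Technical Setup}\label{sec:setup}

The generalised parabolic Anderson model (gPAM) in two dimensions serves as a running example.

\subsection{Trees and Kernels}

We work on $\R^d$ with a scaling $\fs\in\mathbb N^d$. We write $\lambda\cdot x=(\lambda^{\fs_i}x_i)_i$, $|k|_\fs=\sum_i|k_i|^{1/\fs_i}$ and $\langle k\rangle=1+|k|_\fs$. The Fourier multiplier with symbol $q$ is $\Op(q)$.

We use the reduced regularity structures of decorated trees of \cite{BHZ}. Each noise type $l$ has an exponent $\alpha_l\le0$, and each kernel type $t$ has an order $\beta_t>0$. For a tree $\tau$, let $[\tau]$ be its number of noise edges and $|\tau|_0$ its degree computed from the $\alpha_l$ and $\beta_t$. The degree used in the regularity structure is $|\tau|=|\tau|_0-\kappa[\tau]$. Our \textbf{standing assumptions} are the following.
\begin{enumerate}[(1)]
\item The rule is complete and subcritical, and the structure satisfies the hypotheses of \cite{HSt}. The essential one is the absence of variance blow-up, $|\tau|>-|\fs|/2$ for $[\tau]\ge2$; see \cite[Assumption 2.31]{HSt}. As for all rules generated by equations, lowering a derivative on a noise edge does not leave the rule.
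\item The number $\kappa\in(0,1)$ is small and generic. For $[\tau]\ge1$ the degree $|\tau|$ is not an integer, and $|\tau|<0$ if and only if $|\tau|_0\le0$.
\item Each kernel $K_t$ is real, compactly supported and $\beta_t$-regularising \cite[Assumption 5.1]{Hai}. It annihilates polynomials up to a large degree depending only on the structure. Trees with a branch $\cI(X^k)$ are accordingly set to zero.
\end{enumerate}

\begin{defn}[Homogeneous Kernels]\label{def:hom}
The kernels are \textbf{homogeneous} if there are functions $P_t\in C^\infty(\R^d\setminus\{0\})$ with $P_t(\lambda\cdot k)=\lambda^{-\beta_t}P_t(k)$ such that $\widehat K_t-P_t$ and all its derivatives decay faster than any power at infinity.
\end{defn}

This holds for the usual truncations of the Green's functions of $\partial_t-\Delta$, $\partial_t+\Delta^2$ and $-\Delta$. We assume it in Sections \ref{sec:statement} to \ref{sec:support}.

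\subsection{Models and the Renormalisation Group}

For a smooth function $h=(h_l)$, the function $\PPi^{K,h}\tau$ is obtained by reading noise edges as $h_l$, kernel edges as convolutions and nodes as products. The associated canonical model is $\fL(h)$. On a ball $B$ we measure a model $Z$ by
\[
\|Z\|_B=\max_{|\tau|<0}\ \sup_{x\in B}\ \sup_{\lambda\le1}\ \sup_\varphi\ \lambda^{-|\tau|}\,|(\Pi_x\tau)(\varphi_x^\lambda)|,
\]
with the usual test functions $\varphi$, and we measure differences of models in the same way. These seminorms control all other components of an admissible model; see the appendix. Note that $\fL(0)$ is the origin. For a random model we put $\|Z\|_p=\sup_x\big\|\,\|Z\|_{B(x,1)}\big\|_{L^p}$.

Let $\cT_-$ be the finite set of unplanted trees with $|\tau|<0$, $[\tau]\ge2$ and no polynomial decoration at the root. As a set, the renormalisation group is $\cG=\R^{\cT_-}$, with the maximum norm and with identity element $0$. The operator $M^g$ sums over all ways of extracting disjoint subtrees $\sigma_i\in\cT_-$, contracting them and multiplying by $\prod_ig(\sigma_i)$. Polynomial decorations added to $\sigma_i$ are paired with derivatives on the edges leaving $\sigma_i$.

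Let $\cM$ be the closure of the set of models $g\cdot\fL(h)$ associated to $\PPi^{K,h}M^g$. It is a Polish space. We use the following facts. The first three are from \cite[Section 6]{BHZ} and the last is from \cite[Section 2]{HS}.
\begin{enumerate}[(G1)]
\item $\cG$ is a nilpotent Lie group with Lie algebra $\fg=\R^{\cT_-}$. Its action on $\cM$ is jointly continuous, with bounds polynomial in $g$ and in the seminorms. The product is polynomial and \emph{triangular}: $(gg')(\tau)-g(\tau)-g'(\tau)$ depends only on values at trees with fewer than $[\tau]$ noises. The same is true of $\exp(X)(\tau)-X(\tau)$.
\item The maps
\[
(\delta_tg)(\tau)=t^{[\tau]}g(\tau),\qquad (Dg)(\tau)=2^{-|\tau|_0}g(\tau)
\]
are automorphisms of $\cG$ and of $\fg$. In particular $\fg=\bigoplus_m\fg_m$ is graded by the number of noises, and ``graded'' will always refer to this grading. Since $|\tau|_0\le0$ on $\cT_-$, the map $D^{-1}$ does not increase norms.
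\item For $\tau\in\cT_-$ and every smooth admissible $\PPi$, the quantity $(\PPi M^g\tau)(0)-(\PPi\tau)(0)-g(\tau)$ is a universal polynomial in numbers $g(\sigma)$ and $(\PPi\sigma')(0)$ with $[\sigma],[\sigma']<[\tau]$.
\item The formula $T_v(g\cdot\fL(h))=g\cdot\fL(h+v)$ extends to a jointly continuous action of $C^\infty$ on $\cM$, which commutes with $\cG$.
\end{enumerate}

\begin{exmp}[Running Example]
For gPAM we have $d=2$, $\fs=(1,1)$, $\alpha=-1$ and $P(k)=|k|^{-2}$. The set $\cT_-$ consists of $\tau_0=\Xi\,\cI(\Xi)$ and $\tau_{ij}=\partial_i\cI(\Xi)\,\partial_j\cI(\Xi)$ for $i\le j$. The group $\cG$ is $(\R^4,+)$ and $D$ is the identity.
\end{exmp}

\subsection{Smooth Insertions}\label{sec:marks}

A \textbf{marked tree} is a tree with finitely many additional terminal edges, called marks. Each mark stands for multiplication by a given smooth function at its node. Branches without noise are now allowed if they end in marks. The operator $M^g$ acts as before. It never extracts a mark, but derivatives can fall on marks.

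\begin{lem}[Smooth Insertions]\label{lem:marks}
Let $\tau$ be a marked tree. There are $N$ and $R_0$, with $R_0$ depending only on the number of kernel edges and the supports of the kernels, such that the following holds. On $B(y,1)$, the function $\PPi^{K,h}M^g\tau$ is determined by the restrictions to $B(y,R_0)$ of the model $g\cdot\fL(h)$ and of the marks. As an element of $C^{-N}$, it is a locally Lipschitz function of the model and of the marks in $C^N$. Its size and Lipschitz constant are polynomial in $|y|$ and in the norms of these data.
\end{lem}

This is a standard consequence of the extension theorems of \cite{Hai}, and the proof is in the appendix. Two expansions reduce other modifications to marks. Both are obtained by exchanging the sum over extracted subtrees with a sum over subsets of edges.
\begin{enumerate}[(E1)]
\item $\PPi^{K,h+v}M^g\tau$ is the sum of the terms $\PPi^{K,h}M^g\tau'$, where $\tau'$ is obtained by replacing a subset of the noise edges by marks $v$.
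\item Let $K'=K+R$, where $R$ is a Schwartz function annihilating the same polynomials as $K$. Then $\PPi^{K',h}M^g\tau$ is a sum over subsets of kernel edges that are evaluated with $R$ and never extracted. Each term is computed from the leaves downwards. The part above an $R$-edge, convolved with $R$, is a smooth function and serves as a mark for the part below.
\end{enumerate}

\subsection{Noises and the BPHZ Model}

Put $s_l=\alpha_l+|\fs|/2$, and let $\sH^s$ be the Hilbert space with squared norm $\sum_l\|\langle k\rangle^{s_l}\widehat h_l\|_{L^2}^2$. A \textbf{noise} is a centred stationary random distribution $\eta=(\eta_l)$. It has a \textbf{spectral gap} in $\sH^s$ with constant $C$ if
\[
\operatorname{Var}F(\eta)\le C^2\,\E\,\|\mathrm dF(\eta)\|^2_{(\sH^s)^*}
\]
for all cylindrical $F$. By tensorisation and the chain rule, this property passes to independent sums and to Lipschitz images. A noise is \textbf{smooth} if it has smooth realisations and all its derivatives at the origin have all moments.

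Let $\sN_C$ be the class of smooth noises with a spectral gap in the weaker norm $\sH^{s-\kappa/2}$ with constant $C$. For a smooth noise $\eta$, property (G3) gives a unique element $g(\eta)=g^K(\eta)\in\cG$ with
\[
\E\,(\PPi^{K,\eta}M^{g(\eta)}\tau)(0)=0,\qquad\tau\in\cT_-.
\]
This is the BPHZ character, and $Z(\eta)=g(\eta)\cdot\fL(\eta)$ is the BPHZ model.

\begin{thm}[Hairer--Steele \cite{HSt}]\label{thm:HSt}
For all $C,p<\infty$ one has $\sup_{\eta\in\sN_C}\|Z(\eta)\|_p<\infty$.
\end{thm}

These are the uniform bounds of \cite[Sections 5 and 7]{HSt}, in which the law of the noise enters only through its spectral gap constant. See also \cite{BH}.

Call a quantity $Q(\eta)$ \textbf{polynomial} if $\theta\mapsto Q(\eta+\theta\eta')$ is a polynomial of uniformly bounded degree for all jointly stationary smooth noises $\eta,\eta'$. Examples are $g(\eta)$ and $Z(\eta)$.

\begin{lem}[Interpolation]\label{lem:interp}
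Let $Q$ be polynomial and bounded on $\sN_C$ in some seminorm. Suppose that $\eta+\theta\eta'\in\sN_C$ for all $|\theta|\le\Theta$, where $\Theta\ge1$. Then $Q(\eta+\theta\eta')-Q(\eta)$ and its $\theta$-derivative are $O(\Theta^{-1})$ for $|\theta|\le1$.
\end{lem}
\begin{proof}
By Lagrange interpolation on $[-\Theta,\Theta]$, the coefficient of $\theta^j$ is $O(\Theta^{-j})$.
\end{proof}

Let $\xi$ have a spectral gap in $\sH^s$. Put $\xi_\eps=\rho_\eps*\xi$, where $\rho$ is a compactly supported mollifier. Since $|1-\widehat\rho(\eps\cdot k)|\lesssim(\eps\langle k\rangle)^{\kappa/2}$, there is $C$ such that
\begin{equation}\label{eq:cauchy}
\xi_\eps+\theta(\xi_{\eps'}-\xi_\eps)\in\sN_C\qquad\text{for }\eps'\le\eps,\ |\theta|\le\eps^{-\kappa/2}.
\end{equation}
Lemma~\ref{lem:interp} therefore recovers the convergence of $Z(\xi_\eps)$ to the BPHZ model $Z(\xi)$.

\begin{lem}[Comparison]\label{lem:comp}
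Let $K'$ be as in (E2), and let $\eta,v$ be jointly stationary smooth noises. Then $g^{K'}(\eta+v)\,g^K(\eta)^{-1}$ is bounded by a constant that depends only on $K'$, on $\|Z(\eta)\|_p$ for some $p$, and on finitely many moments of derivatives of $v$ at the origin.
\end{lem}
\begin{proof}
Put $\widetilde\PPi=\PPi^{K',\eta+v}M^{g^K(\eta)}$. By (E1), (E2) and Lemma~\ref{lem:marks}, the stated quantities bound $\E|(\widetilde\PPi\tau)(\varphi)|$ for each tree $\tau$ and test function $\varphi$. By stationarity, $x\mapsto\E(\widetilde\PPi\tau)(x)$ is a polynomial of bounded degree. So $\E(\widetilde\PPi\tau)(0)$ is bounded too. The element in question is the one that centres $\widetilde\PPi$. By (G3) it is a polynomial in finitely many of these expectations.
\end{proof}

\section{Definition of the Amplitude Algebra and Main Results}\label{sec:statement}

Fix $m\ge2$ and noise types $\bl=(l_1,\dots,l_m)$. For scalar functions $h_1,\dots,h_m$, let $\PPi^K_\bl[h_1,\dots,h_m]\tau$ be the coefficient of $z_1\cdots z_m$ in $\PPi^{K,h}\tau$, where $h=\sum_iz_ih_i\mathbf e_{l_i}$ and the $\mathbf e_l$ are the coordinate vectors. For momenta $\bk=(k_1,\dots,k_m)$ with $\sum_ik_i=0$, put
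\[
A^K_{\bl,\bk}(\tau)=\big(\PPi^K_\bl[e^{\rmi k_1x},\dots,e^{\rmi k_mx}]\tau\big)(0),\qquad\tau\in\cT_-.
\]
Every kernel edge of $\tau$ has noises on both sides. Hence $A^K_{\bl,\bk}(\tau)$ is a polynomial in the $k_i$ and in derivatives of the $\widehat K_t$ at the partial sums $k_I=\sum_{i\in I}k_i$, where $I$ is a proper non-empty subset of $\{1,\dots,m\}$. Call $\bk$ \textbf{non-exceptional} if none of these $k_I$ vanishes.

\begin{defn}[Amplitudes]
For non-exceptional $\bk$, the \textbf{amplitude} $A_{\bl,\bk}\in\mathbb C^{\cT_-}$ is obtained from $A^K_{\bl,\bk}$ by replacing each $\widehat K_t$ by $P_t$. We let $\fa\subseteq\fg$ be the span of the real and imaginary parts of all amplitudes.
\end{defn}

The amplitude $A_{\bl,\bk}$ vanishes on trees whose noise types differ from $\bl$, and $DA_{\bl,\bk}$ is a positive multiple of $A_{\bl,2\cdot\bk}$. So $\fa=\bigoplus_m\fa_m$ is graded and $D\fa=\fa$.

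\begin{exmp}[Running Example continued]
For $\bk=(k,-k)$ one finds $A(\tau_0)=2|k|^{-2}$ and $A(\tau_{ij})=2k^{i}k^{j}|k|^{-4}$, where $k=(k^1,k^2)$. Hence $\fa$ is the hyperplane $X(\tau_0)=X(\tau_{11})+X(\tau_{22})$.
\end{exmp}

\begin{thm}[Directions of Divergence]\label{thm:algebra}
The space $\fa$ is a Lie subalgebra of $\fg$, and $\cA=\exp(\fa)$ has the following properties.
\begin{enumerate}[(i)]
\item If $g_n\in\cG$, the $h_n$ are smooth and $g_n\cdot\fL(h_n)\to\fL(0)$, then $g_n\cA\to\cA$ in $\cG/\cA$.
\item For every $C$, the set $\{g(\eta)\cA:\eta\in\sN_C\}$ is relatively compact in $\cG/\cA$.
\item If $\xi$ has a spectral gap in $\sH^s$, then $g(\xi_\eps)\cA$ converges to a coset $f_\xi\cA$.
\end{enumerate}
\end{thm}

\begin{defn}[Elliptic Noise]\label{def:elliptic}
A noise is \textbf{elliptic} if it can be written as $\xi_l=\Op(q_l)W_l+\xi'_l$, where
\begin{enumerate}[(1)]
\item the $W_l$ are independent white noises,
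\item the $q_l$ are even measurable functions with $c\langle k\rangle^{-s_l}\le q_l(k)\le C\langle k\rangle^{-s_l}$ for some $c,C>0$,
\item $\xi'$ is a noise independent of $W$ with a spectral gap in $\sH^s$.
\end{enumerate}
\end{defn}

Every Gaussian noise whose spectral density matrix is comparable to $\operatorname{diag}(\langle k\rangle^{-2s_l})$ is elliptic. No regularity of the density and no scaling limit is required. The part $\xi'$ may be non-Gaussian and arbitrarily large.

\begin{thm}[Support Theorem]\label{thm:main}
Let the kernels be homogeneous and let $\xi$ be elliptic. Then
\[
\supp Z(\xi)=\overline{\{g\cdot\fL(h):\ g\in f_\xi\cA,\ h\in C^\infty\}}.
\]
For $g\in\cG$ and smooth $h$, the model $g\cdot\fL(h)$ belongs to the support if and only if $g\in f_\xi\cA$. In particular, two finite renormalisations $g\cdot Z(\xi)$ and $g'\cdot Z(\xi)$ have the same support if and only if $gf_\xi\cA=g'f_\xi\cA$.
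\end{thm}

\begin{thm}[Periodic Version]\label{thm:per}
Let $\Gamma\subset\R^d$ be a discrete subgroup and let $W^\Gamma$ be white noise on $\R^d/\Gamma$. Put $\xi^\Gamma_l=Q_l*W_l^\Gamma$ and $\xi_l=Q_l*W_l$, where $q_l=\widehat Q_l$ is as in Definition~\ref{def:elliptic}. Assume that the $Q_l$ and the homogeneous kernels $K_t$ are supported in a sufficiently small ball about the origin, depending on $\Gamma$ and the structure. Then Theorem~\ref{thm:main} holds for $Z(\xi^\Gamma)=\lim Z(\xi^\Gamma_\eps)$, with the coset $f_\xi\cA$ and with $h$ ranging over smooth $\Gamma$-periodic functions.
\end{thm}

White noise is the case $Q_l=\delta_0$. In applications to equations, the radius at which the Green's function is truncated can be chosen freely.

\section{Rigidity of Canonical Lifts}\label{sec:rigid}

This section is deterministic.

\begin{prop}\label{prop:rigid}
There is a graded Lie subalgebra $\fb$ of $\fg$, contained in $\fa$, with the following property. If $g_n\cdot\fL(h_n)\to\fL(0)$, then $g_n\cB\to\cB$ in $\cG/\cB$, where $\cB=\exp(\fb)$.
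\end{prop}

\begin{proof}
Choose a basis of the annihilator of $\fa$ in the span of $\cT_-$ such that each basis element $\sigma$ is a combination of trees with the same noise types $\bl=(l_1,\dots,l_m)$. Thus $A_{\bl,\bk}(\sigma)=0$ for all non-exceptional $\bk$.

\emph{1) Observables.} Let $R_0$ be a radius for which Lemma~\ref{lem:marks} holds for all marked trees with no more kernel edges than those in $\cT_-$. Enlarge it so that a renormalised smooth model on $B(y,1)$ depends only on the noise on $B(y,R_0)$. Fix a non-zero $\chi\ge0$ in $C_c^\infty(B(0,1))$. Fix $\widetilde\chi\in C_c^\infty$ equal to $1$ on $B(0,3R_0+3)$, and $L$ so large that the translates of $\supp\widetilde\chi$ by $L\Z^d$ are disjoint. Let $\Lambda=(2\pi/L)\Z^d$.

For each $m$ that occurs, choose $p_1,\dots,p_m\in\R^d$ with sum zero and with no proper non-empty partial sum in $\Lambda$. Let $r>0$ be smaller than the distance from all these partial sums to $\Lambda$. Define kernels $K'_t$ with smooth symbols that equal $P_t$ on $\{|k|\ge r\}$ and vanish near the origin. By Definition~\ref{def:hom}, they are of the form allowed in (E2).

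For smooth $h$ and $\lambda\in\{1,\dots,n_0+1\}$, with $n_0$ fixed in Step 4, put
\[
\widetilde h=\sum_{z\in L\Z^d}(\widetilde\chi h)(\cdot-z),\qquad
v_i^\lambda(x)=\sum_{z\in L\Z^d}\chi\big(\lambda(x-z)\big)\,e^{\rmi p_iz}.
\]
Here $\lambda(x-z)$ is the ordinary scalar multiple. Attach the marks $v_1^\lambda,\dots,v_m^\lambda$ to the noise edges of $\sigma$ in all ways that respect the types, using the Leibniz rule on differentiated noise edges. This gives a combination $\sigma^\lambda$ of marked trees with
\[
\PPi^{K',\widetilde h}\sigma^\lambda=\PPi^{K'}_\bl\big[v_1^\lambda\widetilde h_{l_1},\dots,v_m^\lambda\widetilde h_{l_m}\big]\sigma.
\]
Let $\cW$ be the smallest complex vector space that is spanned by marked trees, contains all $\sigma^\lambda$ and is stable under all $M^g$. It is finite-dimensional, because every extraction lowers the number of noises. In each of its trees, every noise edge shares its node with a derivative of some $v_i^\lambda$.

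Fix a Schwartz function $\varphi$ with $\widehat\varphi=1$ near $0$ and $\widehat\varphi=0$ near $\Lambda\setminus\{0\}$. Define
\[
e_h(\tau)=(\PPi^{K',\widetilde h}\tau)(\varphi),\qquad \cV=\operatorname{span}\{e_h:h\in C^\infty\}\subseteq\cW^*.
\]
The function $v_i^\lambda\widetilde h_{l_i}$ is $e^{\rmi p_ix}$ times a smooth periodic function. So it has a rapidly convergent expansion $\sum_{k\in p_i+\Lambda}c_i(k)e^{\rmi kx}$. On plane waves, a tree gives a polynomial times $e^{\rmi(k_1+\dots+k_m)x}$. Testing against $\varphi$ selects total momentum zero and evaluates the polynomial at the origin. All proper partial sums satisfy $|k_I|>r$, so
\begin{equation}\label{eq:null}
e_h(\sigma^\lambda)=\sum_{k_i\in p_i+\Lambda,\ \sum k_i=0}A_{\bl,\bk}(\sigma)\prod_ic_i(k_i)=0 .
\end{equation}

\emph{2) Continuity.} Let $\cG$ act on $\cW^*$ by $(g\cdot e)(\tau)=e(M^g\tau)$. We claim that
\begin{equation}\label{eq:cont}
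g_n\cdot\fL(h_n)\to\fL(h)\quad\Longrightarrow\quad g_n\cdot e_{h_n}\to e_h.
\end{equation}
Expand $K'=K+R$ as in (E2), and consider one of the pieces obtained by cutting the $R$-edges. If the piece has no noise edge, it depends on $n$ only through its marks. If it has a noise edge, it also carries a derivative of some $v_i^\lambda$ as a mark, and this mark survives renormalisation. The piece then vanishes at distance more than $R_0+1$ from $L\Z^d$. Within that distance of a lattice point $z$, Lemma~\ref{lem:marks} expresses it through its marks and the model $g_n\cdot\fL(\widetilde h_n)$ on $B(z,2R_0+1)$. On this ball the model is a translate of $g_n\cdot\fL(h_n)$.

By induction from the leaves, all pieces converge as distributions, with bounds that grow polynomially in space. Convolution with $R$ turns this into convergence of the next marks in polynomially weighted $C^N$ norms. Testing the last piece against $\varphi$ proves \eqref{eq:cont}.

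\emph{3) The group.} Let $\cB=\{g\in\cG:g\cdot\cV=\cV\}$. This subgroup is defined by polynomial equations. If $\exp X\in\cB$, then $\exp(tX)\in\cB$ for all integers $t$, and hence for all real $t$. So $\cB=\exp(\fb)$ for a subalgebra $\fb$. Since $e_{th}(\tau)=t^{[\tau]}e_h(\tau)$, the group $\cB$ is invariant under the $\delta_t$, and $\fb$ is graded.

Suppose that $g_n\cdot\fL(h_n)\to\fL(0)$, and let $e_{h^1},\dots,e_{h^J}$ be a basis of $\cV$. By (G4) and \eqref{eq:cont},
\[
g_n\cdot\cV\ \ni\ g_n\cdot e_{h_n+h^j}\ \longrightarrow\ e_{h^j},\qquad j=1,\dots,J.
\]
As $g_n\cdot\cV$ has dimension $J$, it converges to $\cV$ in the Grassmannian. Orbits of real algebraic actions are locally closed, so the orbit map from $\cG/\cB$ is a homeomorphism onto its image \cite[Sections 2.1 and 3.1]{Zim}. Hence $g_n\cB\to\cB$.

\emph{4) The Lie algebra.} Let $X\in\fb$. Then $X\cdot e_0\in\cV$, so $(X\cdot e_0)(\sigma^\lambda)=0$ by \eqref{eq:null}. We compute this number. The infinitesimal action extracts a single subtree. Since $e_0$ vanishes on trees with a noise edge, the subtree must contain all noises. It is then the whole unmarked tree.

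What remains is one node carrying the marks $\partial^{\gamma_i}v_i^\lambda$ and possibly a monomial. The product of the marks is periodic, because $\sum_ip_i=0$. So the terms with a non-constant monomial are annihilated by $\varphi$, and the others are multiples of
\[
L^{-d}\lambda^{-d+\sum_i|\gamma_i|}\int\prod_i\partial^{\gamma_i}\chi .
\]
Only trees of negative degree are extracted, so $\sum_i|\gamma_i|$ is at most a number $n_0$ that depends only on the structure. Therefore $\lambda^d(X\cdot e_0)(\sigma^\lambda)$ is a polynomial in $\lambda$ of degree at most $n_0$. Its constant term is a positive multiple of $X(\sigma)$. It has $n_0+1$ zeros, so $X(\sigma)=0$. This holds for every $\sigma$ in our basis, and thus $X\in\fa$.
\end{proof}

\section{Linear Response of the BPHZ Character}\label{sec:response}

Define the rescalings
\[
(S_j\eta)_l(x)=2^{j\alpha_l}\eta_l(2^{-j}\cdot x),\qquad \widehat{K^{(j)}_t}(k)=2^{j\beta_t}\widehat K_t(2^j\cdot k).
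\]
A change of variables gives $(\PPi^{K^{(j)},S_j\eta}\tau)(x)=2^{j|\tau|_0}(\PPi^{K,\eta}\tau)(2^{-j}\cdot x)$, and therefore
\begin{equation}\label{eq:scaling}
g^K(\eta)=D^j\,g^{K^{(j)}}(S_j\eta).
\end{equation}

\begin{lem}[Linear Response]\label{lem:response}
Let $\xi$ be elliptic and $n=\dim\fa$. There are integers $m_1,\dots,m_n$ and, for each $J\ge0$, smooth noises $\zeta_J^a$ and elements $X_J^a\in\fa_{m_a}$, $1\le a\le n$, with the following properties.
\begin{enumerate}[(i)]
\item The noise $\zeta^a_J$ is a translation equivariant function of $W$ with spectrum in $\{|k|_\fs\asymp2^J\}$. It satisfies $\|\zeta_J^a(W+h)-\zeta^a_J(W)\|_{\sH^s}\lesssim\|h\|_{L^2}$ uniformly in $J$. The law of $S_J\zeta_J^a$ does not depend on $J$.
\item The families $(X^a_J)_a$ stay in a compact set of bases of $\fa$. If $q_l(k)=\max(1,|k|_\fs)^{-s_l}$, they are independent of $J$ for large $J$.
\item There are $\eps_J>0$ such that the following holds for $\eps\le\eps_J$. The derivative $\partial_\theta\,g(\xi_\eps+\theta\zeta_J^a)|_{\theta=0}$ vanishes on trees with fewer than $m_a$ noises. On trees with $m_a$ noises it equals $-D^JX^a_J+O(2^{-J})$.
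\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis of $\fa$ consisting of vectors $\operatorname{Re}(zA_{\bl,\bk^0})$ with $z\in\{1,\rmi\}$. By continuity of the amplitudes we may assume that $\pm k^0_1,\dots,\pm k^0_{m-1}$ are distinct. Fix one basis vector and drop the index $a$.

Let $r>0$ be small. For $i<m$, let $\widehat\varphi_i\ge0$ be smooth, even, non-zero and supported in $\pm B(k_i^0,r)$. Let $\psi$ be a real Schwartz function such that $\widehat\psi$ is supported in $\pm B(k_m^0,2mr)$ and equals $z$ on $B(k_m^0,mr)$. The field $W^J(x)=2^{-J|\fs|/2}W(2^{-J}\cdot x)$ is again a white noise. Define $\zeta_J$ by
\begin{equation}\label{eq:zeta}
S_J\zeta_J=\Big(\psi*\prod_{i<m}\sin U_i\Big)\,\mathbf e_{l_m},\qquad U_i=\varphi_i*W^J_{l_i}.
\end{equation}
A product of sines is bounded and Lipschitz, and $S_J$ preserves the homogeneous version of the $\sH^s$ norm. This gives (i).

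For fixed $y$, the $U_i(y)$ are independent centred Gaussians, since their spectra are disjoint. So the chaos expansion of $\prod_i\sin U_i(y)$ starts at order $m-1$, with the term $c\prod_iU_i(y)$ for some $c>0$. Conditionally on $\xi'$, a product of $j$ values of $\xi_\eps$ is a polynomial of degree $j$ in $W$. Consequently, all moments of order less than $m$ of $S_J(\xi_\eps+\theta\zeta_J)$ have zero derivative at $\theta=0$.

The derivative of the moments of order $m$ is obtained by pairing each $U_i$ with one of the other $m-1$ factors. The Gaussian part of $S_J\xi_l$ is $\Op(q_{l,J})W_l^J$, where $q_{l,J}(k)=2^{Js_l}q_l(2^J\cdot k)$. Hence, for $[\tau]=m$, the derivative of $\E(\PPi^{K^{(J)},S_J(\xi_\eps+\theta\zeta_J)}\tau)(0)$ at $\theta=0$ converges as $\eps\to0$ to
\begin{equation}\label{eq:resp}
c'\int A^{K^{(J)}}_{\bl,\bk}(\tau)\,\widehat\psi(k_m)\prod_{i<m}\widehat\varphi_i(k_i)\,q_{l_i,J}(k_i)\,\mathrm dk_1\cdots\mathrm dk_{m-1},
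\end{equation}
where $k_m=-\sum_{i<m}k_i$ and $c'>0$.

Since $\bk^0$ is non-exceptional, a signed sum $\sum_i\pm k_i^0$ vanishes only if all signs agree. For small $r$, the integrand is therefore supported near $\bk^0$ and near $-\bk^0$, and the two contributions are complex conjugate. On this support $A^{K^{(J)}}_{\bl,\bk}-A_{\bl,\bk}=O(2^{-JN})$ for every $N$, by Definition~\ref{def:hom}.

Define $X_J$ by \eqref{eq:resp} with $A_{\bl,\bk}$ in place of $A^{K^{(J)}}_{\bl,\bk}$. It is the integral of $\operatorname{Re}(zA_{\bl,\bk})\in\fa_m$ against a positive measure concentrated within distance $O(r)$ of $\bk^0$. The mass of this measure is bounded above and below uniformly in $J$. For small $r$ this gives (ii). Finally, (iii) follows from (G3), by induction on the number of noises, and from \eqref{eq:scaling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Let $\fb$ be as in Proposition~\ref{prop:rigid}, and let $\fm$ be a graded linear complement of $\fb$ in $\fg$. By triangularity, every $g\in\cG$ is uniquely a product $\exp(Y)\exp(X)$ with $Y\in\fm$ and $X\in\fb$. The map $g\mapsto(Y,X)$ is polynomial and commutes with the $\delta_t$. In degree $m$, it consists of the projections of $g$ onto $\fm$ and $\fb$, plus a polynomial in the components of lower degree. The coordinate $Y$ identifies $\cG/\cB$ with $\fm$. For a smooth noise write
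\begin{equation}\label{eq:fa}
g(\eta)=\exp\big(Y(\eta)\big)\,a(\eta),\qquad Y(\eta)\in\fm,\quad a(\eta)\in\cB.
\end{equation}

\emph{1) $Y$ is bounded on $\sN_C$.} Suppose that $\eta_n\in\sN_C$ and $|Y(\eta_n)|\to\infty$. Since $Y(t\eta)=\delta_tY(\eta)$, there are $t_n\to0$ with $|Y(t_n\eta_n)|=1$. The $\tau$-component of $Z(t\eta)$ is $t^{[\tau]}$ times that of $Z(\eta)$. So $Z(t_n\eta_n)\to\fL(0)$ in probability, by Theorem~\ref{thm:HSt}. We can therefore choose realisations $h_n$ of $t_n\eta_n$ with $g(t_n\eta_n)\cdot\fL(h_n)\to\fL(0)$. Proposition~\ref{prop:rigid} gives $Y(t_n\eta_n)\to0$, a contradiction.

\emph{2) $\fb=\fa$.} Apply Lemma~\ref{lem:response} to the Gaussian noise with $q_l=\max(1,|k|_\fs)^{-s_l}$, so that $X_J^a=X^a$ for large $J$. By part (i) of that lemma, $\xi_\eps+\theta\zeta^a_J\in\sN_C$ for $|\theta|\le2^{\kappa J/2}$, with $C$ independent of $J$ and $\eps$. By Step 1 and Lemma~\ref{lem:interp}, the derivative of $Y(\xi_\eps+\theta\zeta^a_J)$ at $\theta=0$ is $O(2^{-\kappa J/2})$. Its component of degree $m_a$ shows that
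\[
\operatorname{pr}_\fm(D^JX^a)\to0\qquad(J\to\infty).
\]
Decompose $X^a=\sum_wX_w$ with $DX_w=2^wX_w$. All exponents $w$ are non-negative. So $\sum_w2^{Jw}\operatorname{pr}_\fm X_w\to0$ forces $\operatorname{pr}_\fm X_w=0$ for every $w$. Thus $X^a\in\fb$ for all $a$, and $\fb=\fa$.

It follows that $\fa$ is a Lie algebra. Statement (i) is now Proposition~\ref{prop:rigid}, and (ii) is Step 1. By Step 1, \eqref{eq:cauchy} and Lemma~\ref{lem:interp}, the family $Y(\xi_\eps)$ is Cauchy. This proves (iii), with $f_\xi=\exp(\lim Y(\xi_\eps))$.
\end{proof}

From now on we renormalise with the factor $a(\eta)\in\cA$ of \eqref{eq:fa}. Put
\[
Z^\circ(\eta)=a(\eta)\cdot\fL(\eta),\qquad Z^\circ(\xi)=\lim_{\eps\to0}Z^\circ(\xi_\eps)=f_\xi^{-1}\cdot Z(\xi).
\]
The quantity $Z^\circ$ is polynomial. It is bounded on each $\sN_C$, because $Y$ and $Z$ are.

\section{Controllability}\label{sec:control}

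Let $\cA_{>m}=\exp(\bigoplus_{m'>m}\fa_{m'})$. This is a normal subgroup of $\cA$, and $\exp(\fa_m)$ is central modulo $\cA_{>m}$. Let $\xi$ be elliptic. For $\theta\in\R^n$ put
\[
\theta\cdot\zeta_J=\sum_a\theta_a\zeta_J^a,\qquad \eta^\theta=\xi_\eps+\theta\cdot\zeta_J,\qquad r_{J,\eps}(\theta)=a(\eta^\theta)\,a(\eta^0)^{-1}\in\cA.
\]

\begin{prop}\label{prop:control}
There are $c>0$ and $J_0$ with the following property. Let $J\ge J_0$, $\eps\le\eps_J$, $m\ge2$ and $X\in\fa_m$ with $|X|\le c$. Then there is $\theta$ with $|\theta|\le1$ and $r_{J,\eps}(\theta)\in\exp(X)\cA_{>m}$.
\end{prop}

\begin{proof}
\emph{1) Removing one scale.} Let $\chi$ be a smooth even symbol, equal to $1$ on $\{|k|_\fs\le1\}$ and supported in $\{|k|_\fs\le2\}$. Put $\cR\eta=\Op(1-\chi)S_1\eta$. Then $\cR^j=\Op(1-\chi)S_j$ for $j\ge1$. We claim that the polynomial quantity
\[
b(\eta)=a(\eta)\,\big(Da(\cR\eta)\big)^{-1}\in\cA
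\]
is bounded on $\sN_C$.

Indeed, let $\eta\in\sN_C$. Then $\cR\eta\in\sN_{C'}$, and the spectral gap bounds all moments of all derivatives of $v=\Op(\chi)S_1\eta$. The difference $K^{(1)}-K$ is smooth by Definition~\ref{def:hom}. By \eqref{eq:scaling} we have $g(\eta)=Dg^{K^{(1)}}(\cR\eta+v)$. Lemma~\ref{lem:comp} now shows that $g(\eta)(Dg(\cR\eta))^{-1}$ is bounded. Since $Y(\eta)$ and $Y(\cR\eta)$ are bounded, so is $b(\eta)$.

\emph{2) Factorisation.} Put
\[
c_j(\theta)=D^{j-J}b(\cR^j\eta^\theta)\quad(0\le j<J),\qquad c_J(\theta)=a(\cR^J\eta^\theta)\,a(\cR^J\eta^0)^{-1},
\]
and $F(\theta)=c_0(\theta)\cdots c_J(\theta)$. Iterating the definition of $b$ gives $a(\eta^\theta)=D^J\big(F(\theta)\,a(\cR^J\eta^0)\big)$. Hence
\begin{equation}\label{eq:conj}
r_{J,\eps}(\theta)=D^J\big(F(0)\,B(\theta)\,F(0)^{-1}\big),\qquad B(\theta)=F(0)^{-1}F(\theta).
\end{equation}
The element $F(0)$ contains the logarithmic divergences and need not be bounded in $J$. We show that $B$ is.

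The operators $\cR^j$ are bounded on $\sH^s$ uniformly in $j$. The noise $\cR^j\zeta^a_J$ has spectrum in $\{|k|_\fs\asymp2^{J-j}\}$, so its Lipschitz constant with values in $\sH^{s-\kappa/2}$ is $O(2^{-\kappa(J-j)/2})$. Therefore
\begin{equation}\label{eq:slack}
\cR^j\eta^\theta\in\sN_C\qquad\text{for }0\le j\le J,\ |\theta|\le2^{\kappa(J-j)/2},
\end{equation}
with $C$ independent of $j$, $J$ and $\eps$. Step 1, Lemma~\ref{lem:interp} and (G2) give, for $j<J$,
\[
|c_j(\theta)|\lesssim1,\qquad|c_j(0)^{-1}c_j(\theta)|\lesssim2^{-\kappa(J-j)/2},\qquad|\theta|\le1.
\]
The same bounds hold for $j=J$. This follows from Lemma~\ref{lem:comp} with $v=\cR^J(\theta\cdot\zeta_J)$, whose moments are bounded uniformly in $J$, and from the boundedness of $Y$.

Let $V_j=c_{j+1}(0)\cdots c_J(0)$. Then $B$ is the ordered product
\[
B(\theta)=\prod_{j=0}^JV_j^{-1}\big(c_j(0)^{-1}c_j(\theta)\big)V_j .
\]
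By triangularity, a product of $N$ bounded elements of $\cG$ has size polynomial in $N$. So the $j$-th factor lies within $O\big((1+J-j)^{C}2^{-\kappa(J-j)/2}\big)$ of the identity. These bounds are summable. Hence $B$ is bounded on $\{|\theta|\le1\}$, uniformly in $J$ and $\eps$.

\emph{3) Inverse function theorem.} By \eqref{eq:conj}, $\log B\colon\R^n\to\fa$ is a polynomial of bounded degree, and it vanishes at $0$. By Step 2 its coefficients are bounded. Conjugation does not change the lowest non-zero graded component of an element of $\fa$. So Lemma~\ref{lem:response}(iii), triangularity and \eqref{eq:conj} give
\[
\partial_{\theta_a}\log B(0)=-X_J^a+O(2^{-J})\quad\text{modulo }\bigoplus_{m'>m_a}\fa_{m'}.
\]
The differential at $0$ is thus bounded and block triangular. For large $J$ its diagonal blocks are uniformly invertible, by Lemma~\ref{lem:response}(ii). Consequently there is $c>0$, independent of $J\ge J_0$ and $\eps\le\eps_J$, such that the image of $\{|\theta|\le1\}$ under $\log B$ contains $\{X\in\fa:|X|\le c\}$.

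Let $X\in\fa_m$ with $|X|\le c$. Then also $|D^{-J}X|\le c$, so $B(\theta)=\exp(D^{-J}X)$ for some $|\theta|\le1$. By \eqref{eq:conj}, $r_{J,\eps}(\theta)$ is conjugate in $\cA$ to $\exp X$. It therefore lies in $\exp(X)\cA_{>m}$.
\end{proof}

\section{Support Theorem}\label{sec:support}

\subsection{An Abstract Criterion}

The next statement is a version, in the presence of a renormalisation group, of the approximation criterion of Aida--Kusuoka--Stroock \cite{AKS}. Its proof uses only that $\cA$ and a Fr\'echet space $V$ act continuously on a Polish space and that the two actions commute. For us, $V$ is the space of smooth functions or of smooth periodic functions. All limits are in probability.

\begin{prop}\label{prop:abstract}
Let $Z$ be a random element of $\cM$ with the following properties.
\begin{enumerate}[(1)]
\item $Z$ is a limit of random elements of $\mathcal O=\{a\cdot T_v\fL(0):a\in\cA,\ v\in V\}$.
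\item The laws of $Z$ and $T_vZ$ are equivalent for all $v$ in a dense subspace of $V$.
\item There are $b_j\in\cA$ and random $v_j\in V$ with $b_j\cdot T_{v_j}Z\to\fL(0)$.
\item For every $m$ and all $X$ near $0$ in $\fa_m$, there are $r_j\in\exp(X)\cA_{>m}$ and random $v_j\in V$ with $r_j\cdot T_{v_j}Z\to Z$.
\end{enumerate}
Then $\supp Z=\overline{\mathcal O}$.
\end{prop}

\begin{proof}
Let $\Sigma=\supp Z$. By (1), $\Sigma\subseteq\overline{\mathcal O}$. By (2) and continuity, $T_v\Sigma\subseteq\Sigma$ for every $v\in V$. In particular $T_vZ\in\Sigma$ almost surely for random $v$, however it depends on $Z$.

We show by downward induction on $m$ that $\Sigma$ is invariant under $\cA_{>m}$. For large $m$ this group is trivial. Assume the claim for $m$, and let $X$ and $r_j=\exp(X)u_j$ be as in (4). Then $u_j\cdot T_{v_j}Z$ lies in $\Sigma$ and converges to $\exp(-X)\cdot Z$. So $\exp(-X)\cdot Z\in\Sigma$ almost surely, and therefore $\exp(-X)\cdot\Sigma\subseteq\Sigma$. The same holds with $-X$ in place of $X$. These elements and $\cA_{>m}$ generate $\cA_{>m-1}$, which completes the induction.

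Thus $\Sigma$ is invariant under $\cA$. By (3) it contains $\fL(0)$, and hence all of $\overline{\mathcal O}$.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify the conditions of Proposition~\ref{prop:abstract} for $Z=Z^\circ(\xi)$.

(1) holds by the definition of $Z^\circ(\xi)$.

(2) Let $v\in C_c^\infty$. It belongs to the Cameron--Martin space of the Gaussian part of $\xi$, so $\xi$ and $\xi+v$ have equivalent laws. The measurable map $\omega\mapsto\lim a(\xi_\eps)\cdot\fL(\rho_\eps*\omega)$ sends $\xi$ to $Z$. By (G4) it sends $\xi+v$ to $T_vZ$.

(3) Fix $\eps'>0$ and put $\eta=\xi_\eps-\rho_{\eps'}*\xi_\eps$. Then $\theta\eta\in\sN_C$ for $|\theta|\le(\eps')^{-\kappa/2}$. By Lemma~\ref{lem:interp}, $\|Z^\circ(\eta)-\fL(0)\|_p\lesssim(\eps')^{\kappa/2}$. On the other hand,
\[
Z^\circ(\eta)=\big(a(\eta)\,a(\xi_\eps)^{-1}\big)\cdot T_{-\rho_{\eps'}*\xi_\eps}Z^\circ(\xi_\eps).
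\]
For fixed $\eps'$, the group element is bounded in $\eps$, by Lemma~\ref{lem:comp} and the boundedness of $Y$. Let $b_{\eps'}\in\cA$ be a limit point as $\eps\to0$. By Fatou's lemma,
\[
\|b_{\eps'}\cdot T_{-\xi_{\eps'}}Z-\fL(0)\|_p\lesssim(\eps')^{\kappa/2}.
\]

(4) Let $X\in\fa_m$ with $|X|\le c$, and let $\theta=\theta_{J,\eps}$ be given by Proposition~\ref{prop:control}. We have
\[
Z^\circ(\eta^\theta)=r_{J,\eps}(\theta)\cdot T_{\theta\cdot\zeta_J}Z^\circ(\xi_\eps).
\]
By \eqref{eq:slack} with $j=0$ and Lemma~\ref{lem:interp}, this model is within $O(2^{-\kappa J/2})$ of $Z^\circ(\xi_\eps)$. For fixed $J$, the element $r_{J,\eps}(\theta)$ is bounded in $\eps$, as in (3). Along a sequence $\eps\to0$ we obtain limits $\theta_J$ and $r_J\in\exp(X)\cA_{>m}$ with
\[
\|r_J\cdot T_{\theta_J\cdot\zeta_J}Z-Z\|_p\lesssim2^{-\kappa J/2}.
\]

Proposition~\ref{prop:abstract} and the identity $Z(\xi)=f_\xi\cdot Z$ give the formula for the support.

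Suppose now that $g\cdot\fL(h)$ lies in the support. Then $f_\xi a_n\cdot\fL(h_n)\to g\cdot\fL(h)$ for some $a_n\in\cA$ and smooth $h_n$. So $g^{-1}f_\xi a_n\cdot\fL(h_n-h)\to\fL(0)$. Theorem~\ref{thm:algebra}(i) gives $g^{-1}f_\xi\cA=\cA$, that is, $g\in f_\xi\cA$. The last assertion of the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Couple $W^\Gamma$ and $W$ so that they agree on a ball $B(0,4r)$ that embeds into $\R^d/\Gamma$. Take the supports so small that $\xi^\Gamma=\xi$ on $B(0,3r)$, and that a renormalised smooth model on $B(0,r)$, tested against functions supported there, depends only on the noise on $B(0,2r)$. For small $\eps$ we then have $g(\xi^\Gamma_\eps)=g(\xi_\eps)$, and the two models agree on $B(0,r)$.

For jointly stationary random models, convergence on $B(0,r)$ implies convergence in $\cM$, by a covering argument. Hence $Z^\Gamma=\lim a(\xi_\eps)\cdot\fL(\xi_\eps^\Gamma)$ exists, and $Z(\xi^\Gamma)=f_\xi\cdot Z^\Gamma$. This is condition (1) of Proposition~\ref{prop:abstract}. Condition (3) transfers in the same way, with the same $b_{\eps'}$. Condition (2) is proved as before.

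For (4), define $\zeta_J^\Gamma$ by \eqref{eq:zeta} with $W^\Gamma$ in place of $W$. The functions $\varphi_i$ and $\psi$ are Schwartz, so $w_J=\theta_J\cdot(\zeta_J^\Gamma-\zeta_J)$ tends to $0$ in $C^\infty(B(0,2r))$, in probability. On $B(0,r)$ we therefore have
\[
r_J\cdot T_{\theta_J\cdot\zeta^\Gamma_J}Z^\Gamma=T_{w_J}\big(r_J\cdot T_{\theta_J\cdot\zeta_J}Z^\circ(\xi)\big)\ \longrightarrow\ Z^\circ(\xi)=Z^\Gamma .
\]
The rest of the proof is unchanged.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Known Supports}

For the Brownian rough path, $d=1$, $P(k)=1/(\rmi k)$ and $\cT_-=\{\Xi_i\cI(\Xi_j)\}$. Since $P$ is odd, $\fa$ is the space of antisymmetric matrices, that is, of pure areas. The It\^o and Stratonovich lifts differ by a multiple of the identity matrix. They therefore belong to different cosets and have different supports.

For gPAM, the support is invariant under exactly those finite renormalisations that preserve $g(\tau_0)-g(\tau_{11})-g(\tau_{22})$. If the equation has no gradient terms, only $\tau_0$ is present and $\cA=\cG$, in agreement with \cite{ChF}.

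In general, $\cA=\cG$ if and only if the trees of $\cT_-$ have linearly independent amplitudes. The support is then all of $\cM$. This is the case for the Wick powers $\cI(\Xi)^m$, in agreement with \cite{TW}.

\subsection{Singular Stochastic PDEs}

Theorem~\ref{thm:per} requires nothing of the structure beyond the standing assumptions. It applies, for example, to the following models.
\begin{itemize}
\item The generalised KPZ equation on $\R\times\T$, and the $\Phi^4_3$ and Yang--Mills--Higgs dynamics on $\R\times\T^3$, with white noise or with any short-range Gaussian noise as in that theorem with $q_l\asymp1$.
\item The $\Phi^4$ equation on $\R\times\T^4$ with $q\asymp\langle k\rangle^{-\delta}$, for every $\delta\in(0,1]$. This reaches arbitrarily close to criticality. Here $|\tau|_0\in\Z+\delta[\tau]$, so logarithmic divergences can occur when $\delta$ is rational. These values need no separate treatment.
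\end{itemize}

If $\mathcal S$ is a continuous map from the space of periodic models to a metric space, then $\supp\mathcal S(Z)=\overline{\mathcal S(\supp Z)}$. Take for $\mathcal S$ the solution map of a subcritical system $\mathcal Lu=F(u,\nabla u,\dots,\xi)$, in any setting in which it is a continuous function of the model. By \cite{BCCH}, $\mathcal S(g\cdot\fL(h))$ solves
\begin{equation}\label{eq:control}
\mathcal Lu=F(u,\nabla u,\dots,h)+\sum_{\tau\in\cT_-}\frac{g(\tau)}{S(\tau)}\,\Upsilon^F[\tau](u,\nabla u,\dots),
\end{equation}
where $\Upsilon^F[\tau]$ is the elementary differential and $S(\tau)$ the symmetry factor of $\tau$. We obtain a Stroock--Varadhan theorem: \emph{the support of the BPHZ solution is the closure of the set of solutions of \eqref{eq:control} with $h$ smooth and $g\in f_\xi\exp(\fa)$.}

\subsection{A Model Whose Support Misses the Cameron--Martin Space}

We now drop Definition~\ref{def:hom}. Write $\pi Z$ for the noise component of a model $Z$.

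\begin{thm}\label{thm:counter}
There are a regularity structure and kernels satisfying the standing assumptions such that the BPHZ model $Z(\xi)$ of white noise on $\T=\R/2\pi\Z$ satisfies
\[
\supp Z(\xi)\cap\pi^{-1}\big(L^2(\T)\big)=\emptyset.
\]
\end{thm}

The component $\tau$ of this model lies in the Wiener chaos of order at most $[\tau]$. So the model defines an AWMS by the Top-Down construction of \cite{CF}. Its support is disjoint from the enhanced Cameron--Martin space and from all renormalisations of it.

\begin{proof}
\emph{1) The structure.} For $i\ge2$ and $1\le a\le n_i$ put
\[
n_i=2^i,\qquad N_i=4^{n_i^2},\qquad w_i=4^{-n_i}N_i/10,\qquad\nu_{ia}=N_i(1+4^{-a}).
\]
The sums $\nu_{ia}+\nu_{ib}$ with $a\le b$ are at mutual distance at least $10w_i$. Let $\psi$ be smooth, with values in $[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put
\[
u_{ia}[h]=N_i^{-5/12}\Op\Big(\psi\Big(\frac{\cdot-\nu_{ia}}{w_i}\Big)\Big)h,\qquad\varrho_i[h]=\sum_a|u_{ia}[h]|^2,\qquad\mu_i=\E\varrho_i[\xi]=N_i^{1/6+o(1)}.
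\]
Define kernels by $K_1'*h=\sum_{i,a}u_{ia}[h]$, by $K_3'*h=\sum_{i,a}\mu_i^{-1/2}u_{ia}[h]$, and by
\[
\widehat{K_2'}(k)=\sum_i\sum_{a\le b}\frac{1+\mathbf 1_{a=b}}{2\mu_i^2}\,\psi\Big(\frac{k-\nu_{ia}-\nu_{ib}}{4w_i}\Big).
\]
Since $w_i=N_i^{1-o(1)}$, we have $|\partial^j\widehat{K'_t}(k)|\lesssim_j\langle k\rangle^{-\beta_t-j}$ for all $j$, with $\beta_1=\beta_3=3/8$ and $\beta_2=1/4$. Hence the $K'_t$ differ by Schwartz functions from kernels $K_t$ with small support that satisfy the standing assumptions. Here complex kernels are split into real and imaginary parts.

Let $u=\cI_1(\Xi)$, and take the rule generated by
\[
\sigma=\bar u^2\,\cI_2(u^2)-2\,\overline{\cI_3(\Xi)}\,\cI_3(\Xi).
\]
It is subcritical. We have $|u|_0=-1/8$, and all trees with at least two noises satisfy $|\tau|_0\ge-1/4>-1/2$. So $Z(\xi)$ exists by Theorem~\ref{thm:HSt} and the coupling in the proof of Theorem~\ref{thm:per}. Neither uses homogeneity.

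\emph{2) A sum of squares.} Write $\langle\cdot\rangle_\T$ for the average over $\T$. The symbol $\widehat{K_2'}$ vanishes on the spectra of all products $u_{ia}u_{i'b}$ with $i\neq i'$. The products $u_{ia}u_{ib}$ with $a\le b$ have disjoint spectra, on which it is constant. For smooth $h$, Parseval's identity gives
\[
\big\langle\PPi^{K',h}\sigma\big\rangle_\T=\sum_i\Big\langle\frac{\varrho_i[h]^2}{\mu_i^2}-2\frac{\varrho_i[h]}{\mu_i}\Big\rangle_\T=\sum_i\big(F_i(h)-1\big),\qquad F_i(h)=\Big\langle\Big(\frac{\varrho_i[h]}{\mu_i}-1\Big)^2\Big\rangle_\T .
\]
With the kernels $K'$, every proper subtree of $\sigma$ has expectation zero. For an odd number of noises this follows from symmetry. For $u^2$, $\bar u^2$ and $\bar u\,\cI_2(u)$ it follows from the Fourier supports. So $g^{K'}(\xi_\eps)$ renormalises $\sigma$ only by subtracting its expectation.

By Lemma~\ref{lem:comp}, $g^{K'}(\xi_\eps)g^K(\xi_\eps)^{-1}$ converges along a subsequence to some $f\in\cG$. By Lemma~\ref{lem:marks} and (E2), the formula
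\[
\Phi(g\cdot\fL(h))=\operatorname{Re}\big\langle\PPi^{K',h}M^{fg}\sigma\big\rangle_\T
\]
extends to a continuous real function on periodic models.

At each point, $\varrho_i[\xi_\eps]/\mu_i$ is an average of $n_i$ independent exponential variables with bounded means. Therefore $\|F_i(\xi_\eps)-\E F_i(\xi_\eps)\|_{L^2}\lesssim n_i^{-1/2}$ uniformly in $\eps$, and $\E F_i(\xi)=1/n_i$. By dominated convergence, almost surely
\[
\Phi(Z(\xi))=\lim_{\eps\to0}\sum_i\big(F_i(\xi_\eps)-\E F_i(\xi_\eps)\big)=\sum_i\big(F_i(\xi)-n_i^{-1}\big).
\]

\emph{3) Conclusion.} The $F_i$ are non-negative and continuous, and $\sum_in_i^{-1}\le1$. So every $Z$ in the support satisfies the closed conditions
\[
\sum_{i\le I}F_i(\pi Z)\le\Phi(Z)+1\qquad\text{for all }I.
\]
If $h\in L^2(\T)$, then $\langle\varrho_i[h]\rangle_\T/\mu_i\to0$, and Jensen's inequality gives $\liminf_iF_i(h)\ge1$. Hence no $Z$ in the support has $\pi Z=h$.
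\end{proof}

\appendix
\section{Minimal Models and Proof of Lemma~\ref{lem:marks}}

An admissible model is determined by the distributions $\Pi_x\tau$ with $|\tau|<0$; see \cite[Proposition 3.31 and Theorem 5.14]{Hai} and \cite[Section 2]{HW}. One argues by induction on the number of edges and then on the degree. For a planted tree, $\Pi$ and $\Gamma$ are given by the extension theorem \cite[Theorem 5.14]{Hai}. For a product, $\Gamma$ is determined by multiplicativity. If the product has positive degree, then $\Pi_x\tau$ is obtained by reconstruction from $\Gamma$ and the trees of lower degree \cite[Proposition 3.31]{Hai}. Each step is locally Lipschitz with polynomial bounds. Only the step for planted trees is non-local, and its range is that of the kernel.

\begin{proof}[Proof of Lemma~\ref{lem:marks}]
Enlarge the rule by allowing terminal edges of new types at every node, and complete it. Give the new types a generic degree so large that every tree containing one of them has positive degree. The enlarged rule is subcritical, and no new tree has to be renormalised.

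Evaluate the new edges as the given smooth functions. After recentring they become Taylor remainders, which satisfy the model bounds with constants controlled by $C^N$ norms. So the canonical lift is a model for the enlarged structure. The same is then true after composition with $M^g$, by \cite[Section 6]{BHZ}. That argument rests on the cointeraction between extraction and recentring, and does not depend on how edges that are never extracted are evaluated.

On trees of negative degree, the resulting model equals $g\cdot\fL(h)$. The induction above therefore determines and bounds its components $\Pi_x$ and $\Gamma_{xy}$ on marked trees, in terms of $g\cdot\fL(h)$ and the marks. Finally, $\PPi^{K,h}M^g\tau$ is a linear combination of the $\Pi_y\tau'$. The coefficients are polynomials in $y$, in derivatives of the marks at $y$, and in the numbers $(\partial^kK_t*\Pi_y\tau'')(y)$ with $|\tau''|+\beta_t-|k|_\fs>0$, where $|k|_\fs$ is here the scaled degree of the multi-index $k$. All of these are controlled by the same data.
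\end{proof}

\end{document}
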